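\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.02in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\ov}{\overline}
\newcommand{\an}{\mathrm{an}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newcommand{\avol}{\widehat{\vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Galois orbits of periodic points]{Galois orbits of periodic points for cohomologically hyperbolic maps}
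\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a dominant rational self-map of a smooth projective variety over a number field, with one dynamical degree larger than all the others. We attach to every place $v$ an invariant mixing probability measure $\mu_v$, and prove that the Galois orbits of any generic sequence of periodic points equidistribute towards $\mu_v$. The cycles have to lie in a fixed dense Zariski open set, which is the whole variety if $f$ is a morphism. No polarization, algebraic stability, energy condition or count of periodic points is assumed. As an application, two cohomologically hyperbolic endomorphisms of a complex projective manifold which share a Zariski dense set of periodic points share a measure of maximal entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two kinds of equidistribution theorems for periodic points. In complex dynamics one averages over all the points of period $n$. In arithmetic dynamics one averages only over the Galois conjugates of a single point, which may be a negligible part of that set, and one does so at every place of the ground field.

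For the first kind, Guedj conjectured that a dominant dynamical degree is enough: the map should then have a canonical mixing measure which describes the distribution of its saddle points \cite{Gue05}. Luo and Zhou \cite{LZ26} recently proved this equidistribution under two hypotheses, a sharp upper bound on the number of periodic points and the existence of an adapted measure of maximal entropy. Their result covers the surface maps of \cite{DDG10} and the birational maps of \cite{dTV10}. See \cite{DNT15} for maps with dominant topological degree, and \cite{Hu26,Li26} for recent work on degree growth and on counting periodic points.

Theorems of the second kind go back to Szpiro--Ullmo--Zhang \cite{SUZ97}, and Yuan \cite{Yua08} proved one for all polarized endomorphisms. They have been extended to H\'enon-type automorphisms \cite{Lee13}, to automorphisms of projective and affine surfaces \cite{CD24,Abb24}, to a class of birational maps of $\Pb^k$ \cite{GV23}, and to endomorphisms for which an ample class is a sum of nef eigenclasses \cite{BS24}. These extensions all start from a canonical height, built from eigenclasses of the map whose sum is big. A general rational map comes with no such height. Its first dynamical degree may even be transcendental \cite{BDJ20}.

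In this paper we show that Guedj's hypothesis alone gives equidistribution of the second kind. We do not construct a canonical height. Instead we work on the variety of orbit segments $(x_{-n},\dots,x_n)$, with the ordinary height of the two end points. This height is bounded on periodic orbits, independently of $n$. On the other hand, its line bundle dominates an exponentially large multiple of the polarization at the middle point $x_0$. The variational argument of \cite{SUZ97,Yua08} can then be run with a very large perturbation in place of a very small one.

Let $K$ be a number field, $X$ a smooth geometrically connected projective variety of dimension $k\ge1$ over $K$, and $f\colon X\dashrightarrow X$ a dominant rational map with indeterminacy set $I(f)$. Fix an embedding $X\subset\Pb^N$. Let $L$ be the restriction of $\cO(1)$, with the standard metrics at the finite places and the Fubini--Study metric at the infinite ones. Denote its height by $h\geq0$ and its curvature at a place $v$ by $\omega_v$. Put
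\[
\deg_j(f^n):=\bigl(L^{k-j}\cdot (f^n)^*L^j\bigr),\qquad d_j:=\lim_{n\to\infty}\deg_j(f^n)^{1/n},
\]
where the intersection is taken on the graph of $f^n$. The map is \emph{cohomologically hyperbolic} if
\begin{equation}\label{eq:hyp}
\lambda:=d_p>\lambda':=\max_{j\ne p}d_j\qquad\text{for some }1\le p\le k .
\end{equation}

For each place $v$ we fix an embedding $\ov K\subset\C_v$. The space $X_v^{\an}$ is $X(\C)$ if $v$ is infinite, and the Berkovich space of $X_{\C_v}$ if $v$ is finite. For $x\in X(\ov K)$, we write $\delta_x$ for the uniform probability measure on the $\mathrm{Gal}(\ov K/K)$-orbit of $x$ in $X_v^{\an}$. A sequence of points is \emph{generic} if every proper Zariski closed subset contains only finitely many of its terms. A sequence of cycles of $f$ is \emph{strict} if every proper Zariski closed subset entirely contains only finitely many of them. For an open set $U\subset X\setminus I(f)$, let $\Per_U(f)\subset X(\ov K)$ be the set of periodic points whose cycle lies in $U$.

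\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp}. There are a dense Zariski open set $U\subset X\setminus I(f)$, equal to $X$ if $f$ is a morphism, and a probability measure $\mu_v$ on $X_v^{\an}$ for every place $v$, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For every generic sequence $(x_i)$ in $\Per_U(f)$ and every $v$, we have $\delta_{x_i}\to\mu_v$. Moreover $h(x_i)$ converges, and its limit does not depend on the sequence.
\item For every strict sequence $(O_i)$ of cycles in $U$ and every $v$, the uniform measures on the sets $\mathrm{Gal}(\ov K/K)\cdot O_i$ converge to $\mu_v$.
\item The measure $\mu_v$ is the limit of the probability measures
\[
\deg_p(f^{2n})^{-1}\,(f^n)_*\bigl(\omega_v^{k-p}\wedge (f^{2n})^*\omega_v^p\bigr).
\]
It integrates $\log\|\sigma\|_v$ for every nonzero section $\sigma$ of a power of $L$ over $K$. In particular it gives no mass to proper subvarieties defined over $\ov K$. It is $f$-invariant and mixing.
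\end{enumerate}
\end{theorem}

\begin{remark}
The set $\Per_U(f)$ is Zariski dense by a theorem of Xie (Theorem \ref{thm:xie} below), so generic sequences exist. The wedge product in (3) is defined precisely in Section \ref{sec:degrees}. At an infinite place, the integrability in (3) implies that $\mu_v$ is adapted in the sense of \cite{LZ26}. When $f$ is not a morphism, we do not know whether one can take $U=X\setminus I(f)$, and we compute the entropy of $\mu_v$ only in the cases of Corollary \ref{cor:period}.
\end{remark}

Matsuzawa and Sano \cite{MS26} proved that the height is bounded on $\Per_U(f)$ for a suitable $U$. To take $U=X$ for morphisms we need a stronger bound, in which the cycle is allowed to leave the open set.

\begin{proposition}\label{prop:height}
If $f$ is a morphism satisfying \eqref{eq:hyp}, there is a proper Zariski closed set $Y\subset X$ such that $h$ is bounded on the union of all the cycles not contained in $Y$.
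\end{proposition}

The next result identifies $\mu_v$ with the measure of complex dynamics, and carries the equidistribution theorem of \cite{LZ26} to all the other places. Let $P_n$ be the set of isolated $n$-periodic points whose orbit avoids $I(f)$, counted without multiplicity.

\begin{corollary}\label{cor:period}
Assume \eqref{eq:hyp} and one of the following conditions:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $f$ is a morphism, and $w$ is any infinite place;
\item at some infinite place $w$, the map $f$ satisfies the hypotheses of \cite[Theorem 1.1]{LZ26} and has an adapted measure of entropy $\log\lambda$.
\end{enumerate}
Then $\mu_w$ has maximal entropy $\log\lambda$, and for every place $v$ the uniform measures on $P_n$ converge to $\mu_v$.
\end{corollary}

Theorem \ref{thm:main} shows that any Zariski dense subset of $\Per_U(f)$ determines all the measures $\mu_v$. For morphisms this has a consequence over $\C$, with no assumption on the field of definition.

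\begin{theorem}\label{thm:common}
Let $f$ and $g$ be cohomologically hyperbolic surjective endomorphisms of a complex projective manifold. If their common periodic points are Zariski dense, then some probability measure is a measure of maximal entropy for both $f$ and $g$.
\end{theorem}

These results and their proofs relate to earlier work as follows.
\medskip

\noindent\textbullet\ Theorem \ref{thm:main} applies to every rational surface map with $d_1\ne d_2$, including the examples of \cite{BDJ20} with transcendental $d_1$. It also applies to every index $p$ in every dimension. To our knowledge, neither the equidistribution of Galois orbits nor the measures at the finite places were available beyond the classes listed above.
\medskip

\noindent\textbullet\ Theorem \ref{thm:common} extends the equality of measures in the unlikely intersection theorems for rational functions \cite{BD11}, polarized endomorphisms \cite{YZ17} and surface automorphisms \cite{CD24}. Those theorems also compare the full sets of (pre)periodic points, which we do not do.
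\medskip

\noindent\textbullet\ The positivity statement in Lemma \ref{lem:kappa} is a form of Xie's recursive inequalities \cite{Xie24}. The idea of letting the polarization degenerate in the variational principle is due to K\"uhne \cite{Kuh22}, and was developed by Balla\"y and Sombra \cite{BS24}. Proposition \ref{prop:var} is a variant of their arguments.
\medskip

Section \ref{sec:heights} proves the variational estimate. Section \ref{sec:orbit} introduces the orbit varieties and proves Proposition \ref{prop:height}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:appl} contains the proofs of Corollary \ref{cor:period} and Theorem \ref{thm:common}, and a version of Theorem \ref{thm:main} for subvarieties.

\section{Heights}\label{sec:heights}

\subsection{Basic notions}

Let $Y$ be a geometrically integral projective variety of dimension $k$ over $K$. We use adelic $\Q$-line bundles on $Y$, written additively; see \cite{Zha95,Yua08,YZ21}. Such a bundle $\ov A$ is \emph{nef} if it is a uniform limit of nef Hermitian models. Heights, arithmetic volumes and arithmetic intersection numbers are divided by $[K:\Q]$.

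Nefness is preserved by pull-back. A nef bundle has nonnegative heights, and the intersection number of $k+1$ nef bundles is nonnegative. At each place, $k$ nef bundles define a positive measure $c_1(\ov A_1)_v\cdots c_1(\ov A_k)_v$ on $Y_v^{\an}$, of mass $(A_1\cdots A_k)$. For $c\geq0$, we denote by $\ov\cO(c)$ the trivial bundle with a constant metric of height $c$. It is nef, and $\ov A^k\cdot\ov\cO(c)=c\,(A^k)$.

A \emph{model function} on $Y_v^{\an}$ is a smooth function if $v$ is infinite, and the function associated with a vertical $\Q$-Cartier divisor on a projective model if $v$ is finite. The model functions defined over finite extensions of $K$ are dense in the space of continuous functions \cite[\S3]{Yua08}. A model function $\varphi$ defined over $K$ gives a metric $\ov\cO(\varphi)$ on the trivial bundle. This is a difference of two nef bundles, and
\begin{equation}\label{eq:test}
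h_{\ov\cO(\varphi)}(y)=w_v\int\varphi\,d\delta_y,\qquad
\ov A^k\cdot\ov\cO(\varphi)=w_v\int\varphi\,c_1(\ov A)_v^k,
\end{equation}
where $w_v>0$ is the weight of $v$ in the product formula.

We need Yuan's bigness theorem and Zhang's fundamental inequality.

\begin{theorem}[{\cite{Yua08,Zha95}; see \cite[\S\S5.2--5.3]{YZ21}}]\label{thm:YZ}\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\ov A$ and $\ov B$ are nef, then $\avol(\ov A-\ov B)\ge\ov A^{k+1}-(k+1)\,\ov A^k\cdot\ov B$.
\item If $\avol(\ov E)>0$, then $E$ is big, and every generic sequence $(y_i)$ in $Y(\ov K)$ satisfies
\[
\liminf_{i\to\infty}h_{\ov E}(y_i)\ge\frac{\avol(\ov E)}{(k+1)\vol(E)}.
\]
\end{enumerate}
\end{theorem}

\subsection{A variational estimate}

In the next statement the points are not assumed to have small height. The gain comes from the size of $s$.

\begin{proposition}\label{prop:var}
Let $\ov M,\ov A,\ov B$ be nef, with $M$ big. Put $\ov D:=\ov A-\ov B$ and $\ov N:=\ov A+\ov B$. Let $s\ge1$ be an integer such that $M-sN$ is pseudo-effective. Let $(y_i)$ be a generic sequence with $h_{\ov M}(y_i)\le H$ and $h_{\ov N}(y_i)\le H$. Then
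\[
\limsup_{i\to\infty}\Bigl|h_{\ov D}(y_i)-\frac{\ov M^k\cdot\ov D}{(M^k)}\Bigr|\le\frac{CH}{\sqrt s},
\]
where $C$ depends only on $k$.
\end{proposition}

\begin{proof}
The letter $C$ denotes constants depending only on $k$. Put $V:=(M^k)$, $m:=\ov M^k\cdot\ov D/V$ and $\ell:=\liminf h_{\ov D}(y_i)$. Since we may exchange $\ov A$ and $\ov B$, it is enough to prove that $\ell\ge m-CH/\sqrt s$. Adding $\ov\cO(H)$ to $\ov A$ increases both $\ell$ and $m$ by $H$. So, after doubling $H$, we may assume that $0\le\ell\le H$.

The classes $M+sN$ and $2M$ are nef, and $2M-(M+sN)$ is pseudo-effective. Hence $((M+sN)^k)\le2^kV$. Theorem \ref{thm:YZ}, applied to the nef bundle $\ov M+s\ov N$, gives
\[
(\ov M+s\ov N)^{k+1}\le(k+1)\,2^kV\,(1+s)H .
\]
Every term in the expansion of the left-hand side is nonnegative. Therefore
\begin{equation}\label{eq:mixed}
0\le\ov M^{k+1-j}\cdot\ov A^{\,r}\cdot\ov B^{\,j-r}\le C\,s^{1-j}HV\qquad(0\le r\le j\le k+1).
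\end{equation}

Let $t:=\lfloor\sqrt s\rfloor$ and $\ov E:=\ov M+t\ov D=(\ov M+t\ov A)-t\ov B$. We expand the lower bound of Theorem \ref{thm:YZ}(1) in powers of $t$. The constant term is $\ov M^{k+1}\ge0$, and the linear term is $(k+1)tmV$. For $j\ge2$ we have $t^js^{1-j}\le1$, so by \eqref{eq:mixed} the remaining terms are bounded by $CHV$. Thus
\[
\avol(\ov E)\ge(k+1)(tm-CH)V.
\]
Moreover,
\[
\vol(E)\le((M+tA)^k)\le(1+t/s)^kV\le(1+C/t)V.
\]
If $tm-CH>0$, Theorem \ref{thm:YZ}(2) gives
\[
tm-CH\le(1+C/t)\liminf h_{\ov E}(y_i)\le(1+C/t)(H+t\ell).
\]
The inequality between the two extreme terms is trivial if $tm-CH\le0$. Since $\ell\le H$, we get $tm\le t\ell+CH$ in both cases. Finally, $t\ge\sqrt s/2$.
\end{proof}

\section{Orbit varieties}\label{sec:orbit}

From now on, $f$ satisfies \eqref{eq:hyp}.

\subsection{Degrees}\label{sec:degrees}

For $a,b\ge0$, let $X_{a,b}\subset X^{a+b+1}$ be the Zariski closure of the set of orbit segments $(x_{-a},\dots,x_b)$ which avoid $I(f)$. Denote its projections by $\pi_j$. The map $\pi_{-a}$ is birational, and $\pi_0$ is generically finite of degree $d_k^a$. Put
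\[
\ov L_j:=\pi_j^*\ov L,\qquad \ov M:=\ov L_{-a}+\ov L_b,\qquad \kappa(a,b):=\frac{(M^{k-1}\cdot L_0)}{(M^k)}.
\]
These bundles are nef and their underlying classes are big. We have $(L_{-a}^{k-r}\cdot L_b^r)=\deg_r(f^{a+b})$. Define the probability measure
\[
\mu_{a,b,v}:=\deg_p(f^{a+b})^{-1}\,(\pi_0)_*\bigl(c_1(\ov L_{-a})_v^{k-p}\,c_1(\ov L_b)_v^p\bigr).
\]
The measure displayed in Theorem \ref{thm:main}(3) is $\mu_{n,n,v}$. By \eqref{eq:hyp}, the term $r=p$ dominates the binomial expansion of $M^k$. Hence, in total variation,
\begin{equation}\label{eq:tv}
\bigl\|\mu_{a,b,v}-(M^k)^{-1}(\pi_0)_*c_1(\ov M)_v^k\bigr\|\longrightarrow0\qquad\text{as }a+b\to\infty.
\end{equation}

We use two inequalities for nef divisors on a projective variety of dimension $k$. The first is Siu's: $A-B$ is big if $(A^k)>k\,(A^{k-1}\cdot B)$. The second is the reverse Khovanskii--Teissier inequality \cite{Dan20,JL23}:
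\begin{equation}\label{eq:rkt}
(A^k)\,(B_1\cdots B_k)\le C\,(A^{k-r}\cdot B_1\cdots B_r)\,(A^r\cdot B_{r+1}\cdots B_k),
\end{equation}
where $C$ depends only on $k$.

We say that $(a,b)\to\infty$ \emph{evenly} if $a,b\to\infty$ and $a/b$ stays in a compact subset of $(0,\infty)$.

\begin{lemma}\label{lem:kappa}
For every $\vep>0$ there is $C>0$ such that
\[
(M^{k-1}\cdot L_0)\le Ce^{\vep(a+b)}\lambda^{a+b}(\lambda'/\lambda)^{\min(a,b)}.
\]
In particular $\kappa(a,b)\to0$ when $(a,b)\to\infty$ evenly. The class $M-sL_0$ is big whenever $0\le s<1/(k\kappa(a,b))$.
\end{lemma}

\begin{proof}
Let $0\le r\le k-1$. Apply \eqref{eq:rkt} with $A=L_0$, taking $L_b$ for the first $r$ factors and $L_0\cdot L_{-a}^{k-1-r}$ for the others. We have
\[
(L_0^k)=d_k^a(L^k),\qquad (L_0^{k-r}\cdot L_b^r)=d_k^a\deg_r(f^b),\qquad (L_0^{r+1}\cdot L_{-a}^{k-1-r})=\deg_{r+1}(f^a).
\]
It follows that
\[
(L_b^r\cdot L_0\cdot L_{-a}^{k-1-r})\le C\deg_{r+1}(f^a)\deg_r(f^b)\le Ce^{\vep(a+b)}d_{r+1}^a\,d_r^b.
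\]
At least one of $d_r$ and $d_{r+1}$ is at most $\lambda'$. Summing over $r$ gives the first assertion. The second follows because $(M^k)\ge\deg_p(f^{a+b})=\lambda^{(1+o(1))(a+b)}$. The last is Siu's inequality.
\end{proof}

\subsection{Heights of cycles}

Fix $n_0$ such that $L_{-n_0}+L_{n_0}-3L_0$ is big on $X_{n_0,n_0}$. This class is $\Q$-linearly equivalent to an effective $\Q$-divisor $E_0$. Put
\[
\Sigma:=I(f)\cup\pi_0(\supp E_0),\qquad U_0:=X\setminus\Sigma .
\]
The height associated with $E_0$ is bounded below outside its support. So there is $H_0$ such that every orbit segment which avoids $I(f)$ satisfies
\begin{equation}\label{eq:convex}
h(x_{-n_0})+h(x_{n_0})\ge3h(x_0)-H_0\qquad\text{if }x_0\notin\Sigma.
\end{equation}
Applying this at a point of maximal height on a cycle, we recover the bound of \cite{MS26}:
\begin{equation}\label{eq:H0}
h\le H_0\quad\text{on }\Per_{U_0}(f).
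\end{equation}

\begin{theorem}[\cite{Xie24}]\label{thm:xie}
For every dense Zariski open set $V\subset X\setminus I(f)$, the set $\Per_V(f)$ is Zariski dense.
\end{theorem}

To handle cycles which meet $\Sigma$, we use the weak dynamical Mordell--Lang theorem \cite{BGT15}. It states that, for a continuous self-map of a Noetherian space, the set of times at which an orbit visits a closed set is the union of a set of density zero and finitely many arithmetic progressions. The next lemma holds for any dominant rational self-map of a variety.

\begin{lemma}\label{lem:sparse}
Let $(O_i)$ be a strict sequence of cycles avoiding $I(f)$, let $x_i\in O_i$, and let $Z$ be a proper Zariski closed set. After passing to a subsequence, there is a set $S\subset\Z_{\ge0}$ of density zero such that, for every $j\ge0$ outside $S$, we have $f^j(x_i)\notin Z$ for all large $i$.
\end{lemma}

\begin{proof}
By Noetherianity, we may assume that $(x_i)$ is a generic sequence in an irreducible subvariety of $X_{\ov K}$. Let $\zeta$ be the generic point of this subvariety. The scheme points whose forward orbit avoids $I(f)$ form a Noetherian space on which $f$ is continuous. This space contains the $x_i$, hence $\zeta$. Put $S:=\{j\geq0:f^j(\zeta)\in Z\}$. If $j\notin S$, then $f^j(x_i)\notin Z$ for large $i$ by genericity.

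Suppose that $S$ contains a progression $r+q\Z_{\ge0}$ with $q\geq1$. By specialization, $f^{r+qt}(x_i)\in Z$ for all $i$ and all $t\ge0$. Then every $O_i$ lies in the union of the images of $Z$ under $f^0,\dots,f^{q-1}$. This union is not Zariski dense, which contradicts strictness. So $S$ has density zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:height}]
There are only countably many closed subsets of $X_{\ov K}$. If the proposition fails, we can therefore find a strict sequence of cycles $O_i$ with $H_i:=\max_{O_i}h\to\infty$. Choose $x_i\in O_i$ with $h(x_i)=H_i$.

The group $\Pic(X)$ is finitely generated, so $f^*$ satisfies a nontrivial polynomial relation on $\Pic(X)\otimes\Q$. Hence there are integers $c_0,\dots,c_m$, not all zero, such that
\begin{equation}\label{eq:rec}
\sum_{r=0}^mc_r\,h\circ f^r=O(1)\quad\text{on }X(\ov K).
\end{equation}
For $j\in\Z$ put $u_i(j):=h(f^j(x_i))/H_i$, where negative iterates are taken along the cycle. Along a subsequence, $u_i$ converges pointwise to a function $u\colon\Z\to[0,1]$ with $u(0)=1$ and $\sum_rc_ru(j+r)=0$ for all $j$. A bounded two-sided solution of a linear recurrence is a linear combination of sequences $\xi^j$ with $|\xi|=1$. So $u$ is almost periodic, and the set $\{j\ge0:u(j)>2/3\}$ has bounded gaps.

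Now apply Lemma \ref{lem:sparse} with $Z=\Sigma$. For $j\ge0$ outside a set of density zero, \eqref{eq:convex} gives
\[
3u(j)\le u(j-n_0)+u(j+n_0)\le2 .
\]
This is a contradiction.
\end{proof}

\subsection{Graphs of the iterates}

The following lemma will be used for mixing. Let $\Gamma_m\subset X\times X$ be the closure of the graph of $f^m$.

\begin{lemma}\label{lem:graphs}
A proper Zariski closed set $W\subset X\times X$ contains only finitely many of the graphs $\Gamma_m$.
\end{lemma}

\begin{proof}
We use the $p$-adic method for the dynamical Mordell--Lang problem. By Theorem \ref{thm:xie}, there is a periodic point $z$, of period $q$, along whose cycle $f$ is \'etale. Enlarge $K$ so that $z$ and $W$ are defined over it. Fix a basis of $T_zX$, and a finite place $\mathfrak p$, of residue characteristic $l$, for which the matrix of $D_zf^q$ lies in $\mathrm{GL}_k(\cO_{\mathfrak p})$.

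Take $\mathfrak p$-adic analytic coordinates at $z$ adapted to this basis, and rescale them. We obtain a neighborhood $\Delta\simeq\cO_{\mathfrak p}^k$ of $z$ on which all iterates of $f$ are defined and given by restricted power series, and on which $f^q$ is congruent to its linear part modulo $l^2$. After replacing $q$ by a multiple, $f^q$ is congruent to the identity modulo $l^2$. By \cite{Poo14}, for every $x\in\Delta$ the sequence $t\mapsto f^{qt}(x)$ is then interpolated by a restricted power series in $t$.

Suppose that $\Gamma_{r+qt}\subset W$ for some $r$ and infinitely many $t$. Choose $x\in\Delta$ lying on no proper subvariety defined over $\ov K$. A nonzero restricted power series has finitely many zeros in $\Z_l$. Hence $(x,f^{r+qt}(x))\in W$ for all $t\ge0$. The fiber of $W$ over $x$ is not the whole of $X$, so the $f^q$-orbit of $x$ is not Zariski dense.

By \cite{AC08}, a map whose very general orbit is not Zariski dense has a nonconstant invariant rational function. So an iterate $g$ of $f$ preserves each fiber of a fibration over a curve. Let $e_0,\dots,e_{k-1}$ be its relative dynamical degrees, and put $e_{-1}=e_k=0$. The product formula \cite{DN11} gives $d_j(g)=\max(e_{j-1},e_j)$. The largest dynamical degree is thus attained at two indices, which contradicts \eqref{eq:hyp}.
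\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Call a sequence $(x_i)$ in $X(\ov K)$ \emph{bounded} if there is $H$ with the following property. For every $n$ and all large $i$, the point $x_i$ is the middle term of an orbit segment $(x_{i,-n},\dots,x_{i,n})$ which avoids $I(f)$ and consists of points of height at most $H$. By \eqref{eq:H0} and Theorem \ref{thm:xie}, bounded generic sequences exist. The following statement does not require the points to be periodic.

\begin{proposition}\label{prop:equi}
For every place $v$, the measures $\mu_{a,b,v}$ converge to a probability measure $\mu_v$ when $(a,b)\to\infty$ evenly. Every bounded generic sequence satisfies $\delta_{x_i}\to\mu_v$, and $h(x_i)$ converges to a limit independent of the sequence.
\end{proposition}

\begin{proof}
Let $(x_i)$ be bounded and generic. Let $\ov D=\ov A-\ov B$ be a difference of nef bundles on $X$. Choose $c\geq1$ such that $cL-A-B$ is ample and $h_{\ov A+\ov B}\le c(h+1)$.

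Fix $a$ and $b$. For large $i$, the orbit segments give points $y_i\in X_{a,b}(\ov K)$ with $\pi_0(y_i)=x_i$. They form a generic sequence, because $\pi_0$ maps proper closed subsets of $X_{a,b}$ to proper closed subsets of $X$. Their heights for $\ov M$ and for $\pi_0^*(\ov A+\ov B)$ are at most $2c(H+1)$, which does not depend on $a$ and $b$. By Lemma \ref{lem:kappa}, Proposition \ref{prop:var} applies with $s=\lfloor1/(2kc\,\kappa(a,b))\rfloor$ as soon as $s\geq1$. We obtain
\begin{equation}\label{eq:main}
\limsup_{i\to\infty}\Bigl|h_{\ov D}(x_i)-\frac{\ov M^k\cdot\pi_0^*\ov D}{(M^k)}\Bigr|\le C\sqrt{\kappa(a,b)},
\end{equation}
with $C$ independent of $a$ and $b$. The right-hand side tends to $0$ when $(a,b)\to\infty$ evenly. So both terms on the left converge, and they have the same limit. The second term does not involve $(x_i)$. The choice $\ov D=\ov L$ gives the assertion on heights.

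Now take $\ov D=\ov\cO(\varphi)$, with $\varphi$ a model function defined over $K$. By \eqref{eq:test} and \eqref{eq:tv}, the integrals $\int\varphi\,d\delta_{x_i}$ and $\int\varphi\,d\mu_{a,b,v}$ converge to the same limit.

If $\varphi$ is defined over a finite extension $K'$, we argue over $K'$. The measures $\mu_{a,b,v}$ do not change. The Galois orbit of $x_i$ over $K$ is a union of Galois orbits over $K'$, and any choice of conjugates of the $x_i$ is again bounded and generic. So the conclusion holds for $\varphi$. The proposition follows from the density of model functions.
\end{proof}

Let $\cP_H$ be the set of periodic points whose cycle avoids $I(f)$ and consists of points of height at most $H$. Every Zariski dense subset of $X(\ov K)$ contains a generic sequence. Hence Proposition \ref{prop:equi} has the following consequence. Given $H$, a continuous function $\varphi$ on $X_v^{\an}$ and $\vep>0$, there is a proper closed set $Z\subset X$, defined over $K$, such that
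\begin{equation}\label{eq:uniform}
\Bigl|\int\varphi\,d\delta_x-\int\varphi\,d\mu_v\Bigr|\le\vep\qquad\text{for all }x\in\cP_H\setminus Z.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $U=X$ if $f$ is a morphism, and $U=U_0$ otherwise. By \eqref{eq:H0} and Proposition \ref{prop:height}, every strict sequence of cycles in $U$ lies in some $\cP_H$. The cycles of a generic sequence of periodic points form a strict sequence. So assertion (1) and the first statement of (3) follow from Proposition \ref{prop:equi}.

\smallskip
\emph{Assertion \textup{(2)}.} The uniform measure on $\mathrm{Gal}(\ov K/K)\cdot O_i$ is the average of the $\delta_x$ over $x\in O_i$. By \eqref{eq:uniform}, it is enough to show that $\#(O_i\cap Z)/\#O_i\to0$ for every proper closed set $Z$.

Suppose that this ratio is at least $\eta>0$ along a subsequence. Going around $O_i$, consider the partial sums of $\mathbf 1_Z-\eta$ over one period. Let $x_i\in O_i$ be a point at which they are minimal. Then
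\[
\#\{0\le j<J:f^j(x_i)\in Z\}\ge\eta J\qquad\text{for every }J\ge1.
\]
Fixing $J$ and letting $i\to\infty$, we see that the set $S$ of Lemma \ref{lem:sparse} has at least $\eta J$ elements below $J$. This is impossible for large $J$.

\smallskip
\emph{Integrability and invariance.} Fix a generic sequence $(x_i)$ in $\cP_{H_0}$. Let $\sigma$ be a nonzero section of $mL$. For large $i$, we have $\sigma(x_i)\neq0$ and
\[
\sum_vw_v\int-\log\|\sigma\|_v\,d\delta_{x_i}=m\,h(x_i)\le mH_0 .
\]
The functions $-\log\|\sigma\|_v$ are lower semicontinuous and bounded below, and all but finitely many are nonnegative. Passing to the limit, we get
\[
\sum_vw_v\int\bigl|\log\|\sigma\|_v\bigr|\,d\mu_v<\infty .
\]
In particular $\mu_v$ gives no mass to proper subvarieties defined over $\ov K$. So every iterate of $f$ is continuous outside a closed $\mu_v$-null set. The sequence $(f(x_i))$ is generic in $\cP_{H_0}$, and $f_*\delta_{x_i}=\delta_{f(x_i)}$. Hence $f_*\mu_v=\mu_v$.

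\smallskip
\emph{Mixing.} The map $f\times f$ has dynamical degrees $\max_rd_rd_{j-r}$ \cite{DN11}, so it is cohomologically hyperbolic. Let $\varphi$ and $\psi$ be continuous on $X_v^{\an}$. They define a continuous function $\varphi\otimes\psi$ on $(X\times X)_v^{\an}$. Apply \eqref{eq:uniform} to $f\times f$. There is a number $\gamma$ and, for every $\vep>0$, a proper closed set $W\subset X\times X$ defined over $K$, such that
\begin{equation}\label{eq:pair}
\Bigl|\int\varphi\otimes\psi\,d\delta_{(x,y)}-\gamma\Bigr|\le\vep\qquad\text{for all }(x,y)\in\cP_{H_0}^2\setminus W.
\end{equation}

We first compute $\gamma$. If $i$ is large, the fiber of $W$ over $x_i$ is a proper subset of $X$. If moreover $j$ is large compared with $i$, no pair of conjugates of $x_i$ and $x_j$ lies in $W$. These pairs form a union of Galois orbits in $X\times X$. Averaging \eqref{eq:pair} over them gives
\[
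\Bigl|\int\varphi\,d\delta_{x_i}\int\psi\,d\delta_{x_j}-\gamma\Bigr|\le\vep .
\]
Therefore $\gamma=\int\varphi\,d\mu_v\int\psi\,d\mu_v$.

By Lemma \ref{lem:graphs}, $\Gamma_m\not\subset W$ for all large $m$. For such an $m$, we have $(x_i,f^m(x_i))\notin W$ when $i$ is large. The integral in \eqref{eq:pair} for this pair is $\int\varphi\cdot(\psi\circ f^m)\,d\delta_{x_i}$. Letting $i\to\infty$, we obtain
\[
\Bigl|\int\varphi\cdot(\psi\circ f^m)\,d\mu_v-\int\varphi\,d\mu_v\int\psi\,d\mu_v\Bigr|\le\vep
\]
for all large $m$. This completes the proof.
\end{proof}

\section{Applications}\label{sec:appl}

We use the following consequence of Yomdin's theorem; see \cite[Chapter 2]{dTV10}. Let $f$ be a surjective endomorphism of a complex projective manifold satisfying \eqref{eq:hyp}, and define $\mu_{a,b}$ as above with a K\"ahler form. Then every cluster value of
\begin{equation}\label{eq:cesaro}
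\frac1n\sum_{j=0}^{n-1}\mu_{j,n-j}
\end{equation}
is invariant and has maximal entropy $\log\lambda$.

\subsection{Points of a given period}

\begin{lemma}\label{lem:count}
For every proper Zariski closed set $Z\subset X$ and every $\eta>\sqrt{\lambda\lambda'}$, we have $\#(P_n\cap Z)=O(\eta^n)$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is a divisor in $|mL|$. Put $a:=\lfloor n/2\rfloor$ and $b:=n-a$. Let $\iota$ be the map $(\pi_{-a},\pi_b)$ on $X_{a,b}$, followed by the Segre embedding. Then $\iota^*\cO(1)=M$, and the diagonal of $X\times X$ is cut out by a linear subspace $\Lambda$.

For $x\in P_n\cap Z$, let $y\in\pi_0^{-1}(Z)$ be the segment of its cycle with $\pi_0(y)=x$. Since the cycle avoids $I(f)$, the map $\pi_{-a}$ is an isomorphism over a neighborhood of $\pi_{-a}(y)$. Hence no component of $\pi_0^{-1}(Z)$ through $y$ is contracted by $\iota$. Moreover $\pi_{-a}(y)\in P_n$, so $\iota(y)$ is an isolated point of $\iota(\pi_0^{-1}(Z))\cap\Lambda$. Distinct points $x$ give distinct points $\iota(y)$. By B\'ezout's inequality,
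\[
\#(P_n\cap Z)\le m\,(M^{k-1}\cdot L_0),
\]
and we conclude with Lemma \ref{lem:kappa}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:period}]
Suppose first that
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}\lambda^{-n}\#P_n>0 .
\end{equation}
By Lemma \ref{lem:count}, the number of points of $P_n$ whose cycle meets $\Sigma$ is at most $n\,\#(P_n\cap\Sigma)=o(\lambda^n)$. The other points lie in $\cP_{H_0}$, and only $o(\lambda^n)$ of them lie in any given proper closed set. The set $P_n$ is Galois-stable, so its uniform measure is the average of the $\delta_x$ over $x\in P_n$. By \eqref{eq:uniform}, this average converges to $\mu_v$ at every place.

In case (2), \cite[Theorem 1.1]{LZ26} shows that $\#P_n\sim\lambda^n$, and that $P_n$ equidistributes at $w$ towards the given measure of entropy $\log\lambda$. So \eqref{eq:lower} holds, and this measure is $\mu_w$.

In case (1), the averages \eqref{eq:cesaro} converge to $\mu_w$ by Proposition \ref{prop:equi}. Hence $\mu_w$ has entropy $\log\lambda$. It remains to check \eqref{eq:lower}. For $p=k$, this follows from \cite{DNT15}. For $p<k$, we use the coding in the proof of \cite[Proposition 1.4]{LZ26}. That proof shows that the natural extension of an adapted ergodic measure of entropy $\log\lambda$ is isomorphic to the measure of maximal entropy of an irreducible positive recurrent Markov shift. The $n$-periodic points of the shift inject into $P_n$. If the shift has period $q$, their number is at least $(q-o(1))\lambda^n$ for $n$ divisible by $q$. Since $\mu_w$ is adapted and mixing, this applies with $q=1$.
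\end{proof}

\begin{remark}
Let $f$ be a morphism over $\Q$ satisfying \eqref{eq:hyp}, whose totally real periodic points are Zariski dense. Then $\mu_\infty$ is carried by $X(\R)$. So the restriction of $f$ to $X(\R)$ has topological entropy $\log\lambda$.
\end{remark}

\subsection{Common periodic points over $\C$}

\begin{proof}[Proof of Theorem \ref{thm:common}]
We spread the two maps out in a family, and apply Proposition \ref{prop:var} on the total space. The use of roots of unity as parameters follows Moriwaki's heights over finitely generated fields \cite{Mor00}.

\smallskip
\emph{Step 1: the family.} There are a number field $K\subset\C$ containing $\sqrt{-1}$, a smooth geometrically connected affine variety $S$ over $K$, and a smooth projective family $\cX\to S$ with fiberwise surjective endomorphisms $f$ and $g$, such that the given maps are the fibers over a $K$-generic point $s_0\in S(\C)$. The dynamical degrees are the same on all fibers. Put $e:=\dim S$. If $e=0$, the result follows from Theorem \ref{thm:main} and Corollary \ref{cor:period}. So assume $e\geq1$.

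After shrinking $S$, there is an \'etale map $\tau\colon S\to\mathbb A^e$. Choose projective compactifications $\ov\cX\to\ov S$ such that $\tau$ extends to a morphism $\ov S\to(\Pb^1)^e$. Let $\ov L$ be a very ample nef bundle on $\ov\cX$, induced by a projective embedding, and let $h$ be its height.

Let $r>0$ be a small rational number, and let $c\in\Q(\sqrt{-1})^e$ be within distance $r$ of $\tau(s_0)$. Let $\ov G$ be the pull-back of $\cO(1,\dots,1)$, with its canonical metric, by $(\tau-c)/r$. It is nef on $\ov S$, and $G$ is big. At the given complex place, the normalized measure $\rho$ defined by $c_1(\ov G)^e$ is the pull-back of Haar measure on the torus $\{|\tau_j-c_j|=r\}$.

By hypothesis, the irreducible components of the loci $\{f^n=g^n=\mathrm{id}\}$ which dominate $S$ have Zariski dense union in $\cX$. In each of them, the points at which the coordinates of $(\tau-c)/r$ are roots of unity are Zariski dense. So there is a generic sequence $(y_i)$ in $\cX(\ov K)$ of common periodic points, lying over parameters $s_i$ with $h_{\ov G}(s_i)=0$. Since $G$ is big and $(s_i)$ is generic, any ample height $h_S$ on $\ov S$ is bounded on $(s_i)$.

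\smallskip
\emph{Step 2: heights.} The Picard group of the generic fiber is finitely generated, and Lemma \ref{lem:kappa} holds on that fiber. The linear equivalences behind \eqref{eq:convex} and \eqref{eq:rec} extend over a dense open subset of $S$. So these two estimates hold on $\cX$, the first one outside a proper closed set, with errors $O(1+|h_S|)$. These errors are bounded over the $s_i$. The proof of Proposition \ref{prop:height}, with Lemma \ref{lem:sparse} applied in $\cX$, now shows that $h$ is bounded on the $f$-cycles and on the $g$-cycles of the $y_i$.

\smallskip
\emph{Step 3: equidistribution.} Let $\ov\cX_{a,b}$ be the orbit variety of $f$ on $\ov\cX$. It has dimension $k+e$. For an integer $R\geq1$, put
\[
\ov M_R:=\ov L_{-a}+\ov L_b+R\,\ov G .
\]
The heights of the orbit segments of the $y_i$ for $\ov M_R$ are bounded independently of $a$, $b$ and $R$. Since $G$ comes from a base of dimension $e$, the terms of order $R^e$ dominate as $R\to\infty$. Thus
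\[
\frac{(M_R^{k+e-1}\cdot L_0)}{(M_R^{k+e})}\longrightarrow\frac{k}{k+e}\,\kappa(a,b),
\]
where $\kappa$ is computed on the generic fiber. For the same reason, the normalized measure $c_1(\ov M_R)^{k+e}$ converges to the integral against $\rho$ of the normalized measures $c_1(\ov L_{-a}+\ov L_b)^k$ on the fibers.

For large $R$, Siu's inequality and Proposition \ref{prop:var} give \eqref{eq:main} on $\ov\cX$, with $M_R$ and $k+e$ in place of $M$ and $k$. Let $R\to\infty$, and then let $(a,b)\to\infty$ evenly. Using \eqref{eq:tv} on the fibers, and arguing in the same way for $g$, we get
\[
\lim_{i\to\infty}\delta_{y_i}=\lim\int\mu^{f}_{a,b,s}\,d\rho(s)=\lim\int\mu^{g}_{a,b,s}\,d\rho(s)
\]
as measures on $\ov\cX(\C)$. Here $\mu^f_{a,b,s}$ and $\mu^g_{a,b,s}$ are the measures $\mu_{a,b}$ of the two maps on the fiber over $s$.

The sheet of the torus near $s_0$ is open and closed in the support of $\rho$. Let $\rho_r$ be the normalized restriction of $\rho$ to this sheet. Let $\nu_r$ be the normalized restriction of the common limit above to the fibers over this sheet. Then $\nu_r$ is the limit of the $\rho_r$-integrals of the averages \eqref{eq:cesaro}, both for $f$ and for $g$.

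\smallskip
\emph{Step 4: shrinking the torus.} Let $\varphi$ be a continuous function on $\ov\cX(\C)$. Let $\Phi(s)$ be the maximum of $\int\varphi\,d\nu$ over the measures of maximal entropy $\nu$ of $f_s$. By the statement about \eqref{eq:cesaro} and Fatou's lemma,
\[
\int\varphi\,d\nu_r\le\sup_{\supp\rho_r}\Phi .
\]
Near $s_0$, the family is a smooth family of $C^\infty$ maps of one compact manifold, with constant topological entropy. For such maps, entropy is upper semicontinuous jointly in the map and the measure \cite{Yom87,New89}. Hence $\Phi$ is upper semicontinuous.

Let $\nu$ be a cluster value of $\nu_r$ as $r\to0$. It is carried by the fiber over $s_0$, and $\int\varphi\,d\nu\le\Phi(s_0)$ for every $\varphi$. The measures of maximal entropy of $f_{s_0}$ form a compact convex set, so $\nu$ is one of them by the Hahn--Banach theorem. The same argument applies to $g_{s_0}$ and the same measure $\nu$.
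\end{proof}

\subsection{Subvarieties}

For birational maps the method also treats sequences which are not generic in $X$. For curves and H\'enon maps, a statement of this type is the starting point of the work of Dujardin and Favre on the dynamical Manin--Mumford problem \cite{DF17}.

\begin{proposition}
Let $f$ be birational and satisfy \eqref{eq:hyp}. Let $V\subset U_0$ be a dense open set on which $f$ is an open immersion. Let $Z\subset X$ be a geometrically integral subvariety of positive dimension, defined over $K$, in which $Z\cap\Per_V(f)$ is Zariski dense. Then for every place $v$ there is a probability measure $\mu_{Z,v}$ on $Z_v^{\an}$ such that $\delta_{x_i}\to\mu_{Z,v}$ for every sequence in $Z\cap\Per_V(f)$ which is generic in $Z$.
\end{proposition}

\begin{proof}
All positive and negative iterates of $f$ are local isomorphisms at the points of $\Per_V(f)$. So, for $m\geq1$, the orbit segments centered at the points of $Z\cap\Per_V(f)$ are dense in a subvariety $Z_m\subset X_{mn_0,mn_0}$, and $\pi_0\colon Z_m\to Z$ is birational. No projection of $Z_m$ is contained in $\Sigma$.

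Let $\Lambda_j$ be the restriction of $L_{jn_0}$ to $Z_m$, and write $\le$ for the pseudo-effective order. Pulling back $E_0$ gives $3\Lambda_j\le\Lambda_{j-1}+\Lambda_{j+1}$ for $|j|<m$. Put $N_j:=\Lambda_j+\Lambda_{-j}$. Then $\frac32N_0\le N_1$, and $3N_j\le N_{j-1}+N_{j+1}$ for $1\le j<m$. By induction, $\frac32N_j\le N_{j+1}$ for $0\le j<m$. Hence
\[
2(3/2)^m\,\Lambda_0\le\Lambda_{-m}+\Lambda_m .
\]
Use this inequality in place of Lemma \ref{lem:kappa}, together with \eqref{eq:H0}. The proof of Proposition \ref{prop:equi} then shows that $\delta_{x_i}$ converges, and that its limit is the limit as $m\to\infty$ of the normalized measures $(\pi_0)_*c_1(\ov M|_{Z_m})_v^{\dim Z}$.
\end{proof}

\end{document}
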